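\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\sign}{\mathrm{sign}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Spin}{\mathrm{Spin}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{The eta invariants of hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{58J28, 11F06, 11F72, 57R20}
\keywords{Eta invariants; Arithmetic hyperbolic manifolds; Geometric boundaries; Dedekind sums}

\begin{abstract}
We determine the eta invariants of closed arithmetic hyperbolic manifolds of simplest type: in every dimension $4k-1$, they are exactly the rational numbers. Hence every root of unity is the central value of one of Millson's zeta functions, and in each of these dimensions some closed hyperbolic manifolds are not geometric boundaries. The proof rests on an exact formula for the change of the eta invariant when a manifold is cut and reglued along a branched totally geodesic hypersurface. In dimensions $3$ and $7$, we also find closed hyperbolic manifolds none of whose finite covers is a geometric boundary.
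\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Our aim is to find out which numbers occur as eta invariants of closed hyperbolic manifolds.

Let $M$ be a closed oriented Riemannian manifold of dimension $4k-1$, and let $\eta(M)$ be the eta invariant of its odd signature operator \cite{APS1}. When $M$ is hyperbolic, Millson \cite{Mi} built a zeta function $\mathcal Z_M(s)$ out of the closed geodesics of $M$, and proved that
\begin{equation}\label{eq:millson}
\mathcal Z_M(0)=\exp\left(i\pi\eta(M)\right).
\end{equation}
Moscovici and Stanton \cite{MS} extended this to compact locally symmetric spaces. They showed that the relevant orbital integrals vanish outside a short list of groups, which contains $\SO(4k-1,1)$. Bismut \cite{Bi} computed these orbital integrals with the hypoelliptic Laplacian, and Li \cite{Li} treated the equivariant case. These formulas involve an analytic continuation. They do not tell which values $\eta(M)$ takes, nor even whether it can fail to be an integer.

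The last question has a geometric meaning. We say that $M$ \emph{bounds geometrically} if it is the totally geodesic boundary of a compact oriented hyperbolic manifold. Long and Reid \cite{LR} observed that $\eta(M)$ is then an integer. In dimension $3$, Meyerhoff and Neumann \cite{MN} had used Dehn filling to show that eta invariants are dense in $\R$, and this gave the first hyperbolic manifolds that do not bound geometrically. Hyperbolic Dehn filling is not available in higher dimensions. Chen \cite{Ch} found closed hyperbolic manifolds that are not even topological boundaries in all dimensions $n\ge4$ with $n\not\equiv 3 \bmod 4$. To our knowledge, the remaining dimensions $7,11,15,\ldots$ were open, and no hyperbolic manifold of such a dimension was known to have a nonintegral eta invariant.

Our main result, Theorem \ref{Tmain}, is the following.
\begin{quote}
\emph{For every $k\ge1$, the set of eta invariants of closed connected oriented arithmetic hyperbolic manifolds of simplest type and of dimension $4k-1$ is equal to $\Q$.}
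\end{quote}
It follows that eta invariants of hyperbolic manifolds are dense in $\R$ in every dimension $4k-1$, that \eqref{eq:millson} takes every root of unity as a value, and that nonbounding manifolds exist in all the dimensions left open by \cite{Ch}.

A rational eta invariant can become an integer in a finite cover, and no irrational example is known \cite{NY}. In Theorem \ref{Tvirt}, we get around this difficulty for the other arithmetic lattices of dimensions $3$ and $7$ listed there.
\begin{quote}
\emph{No manifold commensurable with the Weeks manifold, or with a closed trialitarian hyperbolic $7$-manifold, bounds geometrically.}
\end{quote}

We now explain the proof of the main result. In dimension $3$, Meyerhoff and Ruberman \cite{MR} computed the change of $\eta$ when a manifold is cut along a surface and reglued by an isometry of finite order. The answer is a sum over the fixed points of the isometry. In high dimensions, the fixed points of isometries of arithmetic manifolds are hard to control, so we use free actions only. We cut along a \emph{book}: a totally geodesic hypersurface whose sheets meet, $q$ at a time, along a binding $Z$ of codimension $2$. We reglue the sheets by a deck transformation. The result is again hyperbolic, but the holonomy of the normal bundle of $Z$ has changed.

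In Theorem \ref{Tmut}, we express the change of $\eta$ in terms of twisted eta invariants of $Z$. The formula is exact, and not just valid modulo $\Z$, because the book can be embedded so that its homology injects. A book is also a cycle modulo $q$, so it defines flat line bundles on the ambient manifold. The same formula computes their eta invariants. The ambient manifold can then serve as a binding two dimensions higher. Starting from a circle, we obtain higher dimensional Dedekind sums \cite{Za} with large denominators, and these generate $\Q$.

The gluing argument is a variant of Wall's \cite{Wa}. The embeddings rely on the work of Bergeron, Haglund and Wise \cite{BHW,HW1,HW2}. Separability was used to raise the dimension by Kolpakov, Reid and Slavich \cite{KRS}, and then in \cite{MRS,Ch}. The use of Galois conjugate volumes in Theorem \ref{Tvirt} follows ideas from the theory of Bloch invariants \cite{NY}.

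Section \ref{sec:eta} collects what we need on eta invariants. In section \ref{sec:book}, we construct the books and state two embedding results, whose proofs are postponed to section \ref{sec:emb}. Section \ref{sec:mut} contains the exact formula, and section \ref{sec:cot} evaluates it. The two results above are proved in sections \ref{sec:val} and \ref{sec:gal}.

Homology has complex coefficients unless a local system is indicated. Hyperbolic manifolds are connected. For $q\ge2$ and $j\in\Z/q\Z$, we write $\mathbf e(j)=\exp(2i\pi j/q)$.

\section{Eta invariants and gluing}\label{sec:eta}
This section is purely Riemannian. We recall the signature theorem in subsection \ref{sub:aps}, and prove a gluing formula in subsection \ref{sub:glu}. Subsection \ref{sub:saw} treats circles and spheres.

\subsection{The signature theorem}\label{sub:aps}
Let $Y$ be a closed oriented Riemannian manifold of odd dimension, and let $E$ be a unitary flat bundle on $Y$. We denote by $\eta(Y;E)$ the eta invariant of the odd signature operator acting on $E$-valued even forms. It changes sign with the orientation. If $V$ is a compact oriented manifold of even dimension, with a metric that is a product near $\partial V$, and if $E$ is a unitary flat bundle on $V$, then by \cite[Theorem 2.2]{APS2},
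\begin{equation}\label{eq:aps}
\sign(V;E)=\mathrm{rk}(E)\int_VL-\eta(\partial V;E).
\end{equation}
Here $L$ is the Hirzebruch form. For a hyperbolic metric, $L$ vanishes in positive degrees.

We use two standard consequences of \eqref{eq:aps}. First, take $V=Y\times[0,1]$. Then the variation of $\eta(Y;E)$ along a path of metrics is $\mathrm{rk}(E)$ times the integral of a form determined locally by the path. Second, if $Y'\to Y$ is a cover of degree $d$, then
\begin{equation}\label{eq:rat}
\eta(Y')-d\,\eta(Y)\in\Q.
\end{equation}
Indeed, the odd dimensional oriented bordism groups of a finite group are finite. So a multiple of the cover bounds a cover, and the integrals in \eqref{eq:aps} cancel.

If $Y'$ is closed and of even dimension, separation of variables gives
\begin{equation}\label{eq:prod}
\eta(Y\times Y';E\boxtimes E')=\pm\,\eta(Y;E)\,\sign(Y';E'),
\end{equation}
with a sign that depends only on the dimensions. This holds separately on each isotypic component of a finite group acting on $Y'$. It therefore remains true when $Y'$ is the quotient orbifold.

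\subsection{An exact gluing formula}\label{sub:glu}
Let $A_1,A_2,A_3$ be compact oriented Riemannian manifolds of dimension $2e+1$ with the same boundary $B$, whose metrics are products near $B$. Suppose that they carry unitary flat bundles that are identified over $B$. We call all these bundles $E$. Set $Y_{ij}=A_i\cup_B(-A_j)$.

\begin{prop}\label{Pglu}
If $H_e(A_2;E)\to H_e(Y_{12};E)$ is injective, then
\[
\eta(Y_{13};E)=\eta(Y_{12};E)+\eta(Y_{23};E).
\]
\end{prop}
\begin{proof}
Let $\mathsf H$ be a right-angled hexagon whose metric is a product near each side. Attach the $A_i\times[0,1]$ to $B\times\mathsf H$ along three alternate sides. We get a manifold $V$ with boundary $Y_{12}\sqcup Y_{23}\sqcup Y_{31}$. The collars of $B$ in the $Y_{ij}$ have been lengthened, which does not change their eta invariants. The form $L$ is pulled back from $A_i$ on $A_i\times[0,1]$, and from $B$ on $B\times \mathsf H$. So its integral vanishes. By \eqref{eq:aps}, it is enough to show that $H_{e+1}(\partial V;E)\to H_{e+1}(V;E)$ is onto, since the intersection form of $V$ is then zero.

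Let $K_i$ be the kernel of $H_e(B;E)\to H_e(A_i;E)$. Our hypothesis gives $K_1\subset K_2$. The manifold $V$ retracts onto the union of the $A_i$ along $B$. So, modulo classes coming from the $A_i$, a class in $H_{e+1}(V;E)$ is given by a triple $(x_1,x_2,x_3)\in K_1\times K_2\times K_3$ with zero sum. This triple is the sum of $(x_1,-x_1,0)$, which comes from $Y_{12}$, and of $(0,x_1+x_2,x_3)$, which comes from $Y_{23}$.
\end{proof}

\subsection{The sawtooth function}\label{sub:saw}
Set $G=\Z/q\Z$. Define $\sigma:G\to\Q$ by $\sigma(0)=0$, and $\sigma(j)=1-2j/q$ for $0<j<q$. For a function $f$ on $G$, put $\widehat f(g)=\sum_jf(j)\mathbf e(jg)$. Then $\sigma$ is odd, and
\begin{equation}\label{eq:four}
\widehat\sigma(0)=0,\qquad \widehat\sigma(g)=i\cot(\pi g/q)\quad\text{for }g\neq0.
\end{equation}
If $u\in H^1(Y;G)$ and $j\in G$, we write $\eta(Y;ju)$ for the eta invariant twisted by the flat line bundle with holonomy $\mathbf e(ju)$. If $u$ generates $H^1(S^1;G)$ in the standard way, then
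\begin{equation}\label{eq:circ}
\eta(S^1;ju)=\pm\sigma(j).
\end{equation}

Let $\Sigma$ be a $2$-sphere with cone points of order $q$. Let $E$ be a flat orbifold line bundle on $\Sigma$, with holonomies $\mathbf e(\alpha_r)$ around the cone points. Then
\begin{equation}\label{eq:sph}
\sign(\Sigma;E)=\pm\sum_r\sigma(\alpha_r).
\end{equation}
This is clear if $E$ is trivial. Otherwise, represent the nonzero $\alpha_r$ in $]0,q[$. By Riemann--Roch, the two Hodge numbers of $H^1(\Sigma;E)$ are $\sum\alpha_r/q-1$ and $\sum(1-\alpha_r/q)-1$, and \eqref{eq:sph} is their difference. The signs in \eqref{eq:circ} and \eqref{eq:sph} depend only on orientation conventions.

\section{Books in arithmetic hyperbolic manifolds}\label{sec:book}
In subsection \ref{sub:lat}, we fix a tower of arithmetic groups and state an embedding theorem for their subgroups. Books are constructed in subsection \ref{sub:book}, and mutations in subsection \ref{sub:mut}.

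\subsection{A tower of lattices}\label{sub:lat}
Let $F\subset\R$ be a totally real number field. Consider a quadratic form over $F$ that has signature $(n,1)$ over $\R$, and is positive definite at the other real places. A lattice of $\SO^+(n,1)$ is of \emph{simplest type} if it is commensurable with the integral orthogonal group of such a form. It is cocompact when $F\ne\Q$.

Fix $m\ge3$, and set $\zeta=\exp(2i\pi/m)$. Take $F\neq\Q$ containing $\cos(2\pi/m)$. Choose $c\in\mathcal O_F$ that is positive, and whose other conjugates are negative. Let $\mathcal L_1$ be $\mathcal O_F^2$ with the form $x_1^2-cx_0^2$. For $n\geq3$ odd, define inductively
\[
\mathcal L_n=\mathcal L_{n-2}\oplus\mathcal O_F[\zeta],
\]
where the last summand carries the form $|z|^2$. For $n$ odd, let $\Gamma_n\subset\SO^+(n,1)$ be the stabilizer of $\mathcal L_n$. For $n\ge3$, let $\Gamma_{n-1}\subset\Gamma_n$ be the stabilizer of the vector $\zeta-\overline\zeta$ of the last summand. We get cocompact lattices $\Gamma_{n-2}\subset\Gamma_{n-1}\subset\Gamma_n$ of simplest type, acting on $\HH^{n-2}\subset\HH^{n-1}\subset\HH^n$.

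If $q$ divides $m$, the rotation $R$ of angle $2\pi/q$ about $\HH^{n-2}$ lies in $\Gamma_n$ and commutes with $\Gamma_{n-2}$. The reflection in $\HH^{n-1}$ preserves $\mathcal L_n$.

A \emph{$\Gamma_n$-manifold} is a manifold with an atlas modelled on $\HH^n$ whose transition maps lie in $\Gamma_n$. Orbifolds are treated in the same way. A closed connected $\Gamma_n$-manifold is the quotient of $\HH^n$ by a torsion-free subgroup of finite index of $\Gamma_n$.

\begin{thm}\label{Temb}
Let $\Gamma\subset\SO^+(n,1)$, $n\ge2$, be a cocompact lattice of simplest type. Let $\Lambda\subset\Gamma$ be torsion-free and convex cocompact, let $K\subset\Lambda\backslash\HH^n$ be compact, and let $u:\Lambda\to G$ be a homomorphism. There is a torsion-free subgroup $\Gamma'\supset\Lambda$ of finite index in $\Gamma$ such that:
\begin{enumerate}
\item $K$ embeds in $\Gamma'\backslash\HH^n$;
\item $u$ extends to $\Gamma'$, and for every $j\in G$, the map $H_*(\Lambda;\mathbf e(ju))\to H_*(\Gamma';\mathbf e(ju))$ is injective.
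\end{enumerate}
\end{thm}
The proof is given in subsection \ref{sub:pemb}.

\subsection{The manifolds $\cN(a,b)$}\label{sub:book}
Let $n=2e+1\ge3$, let $q\ge2$ divide $m$, and set $G=\Z/q\Z$. Our data are a closed connected $\Gamma_{n-2}$-manifold $Z=\Lambda_Z\backslash\HH^{n-2}$ and a class $u\in H^1(Z;G)$.

Let $\ell>0$ be large. By Theorem \ref{Temb} applied to $\Gamma_{n-1}$, there is a closed manifold $W=\Lambda_W\backslash\HH^{n-1}$ that contains $Z$, with an embedded tubular neighbourhood of radius $\ell$. Moreover $u$ extends to $W$, and
\begin{equation}\label{eq:inj}
H_*(Z;\mathbf e(ju))\longrightarrow H_*(W;\mathbf e(ju))\quad\text{is injective for all }j\in G.
\end{equation}
In particular $Z$ does not separate $W$. Cutting $W$ along $Z$, we get a connected manifold $P$ with two boundary components $Z_+,Z_-$. Near $Z_\pm$, it is modelled on one of the two halves $\HH_\pm$ into which $\HH^{n-2}$ divides $\HH^{n-1}$.

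We thicken $P$ into a compact $\Gamma_n$-orbifold $T$. Away from $Z_\pm$, we take a thin tubular neighbourhood of $W$ in $\Lambda_W\backslash\HH^n$. Near $Z_\pm$, we take a thin neighbourhood of the image of $\HH_\pm$ in $(\Lambda_Z\times\langle R\rangle)\backslash\HH^n$. The two models agree where they overlap. As a smooth orbifold,
\begin{equation}\label{eq:T}
T=(Z\times D_+)\cup(P\times[-1,1])\cup(Z\times D_-).
\end{equation}
Here $D_\pm$ is a disc with one cone point of order $q$, and $Z\times D_\pm$ is attached along the product of $Z$ with an arc of $\partial D_\pm$. We regard $P$ as extended, inside $Z\times D_\pm$, up to the singular locus.

The group $\pi_1^{\mathrm{orb}}(T)$ is obtained from $\pi_1(P)$ by adding two meridians $\mu_\pm$ of order $q$, where $\mu_\pm$ commutes with $\pi_1(Z_\pm)$. We orient both meridians so that they cross $P$ in the positive normal direction. For $a,b\in G$, define homomorphisms $\varphi_{a,b},\theta:\pi_1^{\mathrm{orb}}(T)\to G$ by
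\begin{align*}
&\varphi_{a,b}=u\ \text{ on }\pi_1(P),&&\varphi_{a,b}(\mu_+)=a,&&\varphi_{a,b}(\mu_-)=b,\\
&\theta=0\ \text{ on }\pi_1(P),&&\theta(\mu_+)=1,&&\theta(\mu_-)=1.
\end{align*}
Thus $\theta$ is the intersection number with $P$, and it is canonically trivial on $T\setminus P$. Also
\begin{equation}\label{eq:shift}
\varphi_{a+s,b+s}=\varphi_{a,b}+s\theta .
\end{equation}

\begin{defin}
If $a,b$ are units of $G$, let $\cN(a,b)$ be the $G$-cover of $T$ defined by $\varphi_{a,b}$. The inverse image of $P$ is called the \emph{book}. The inverse images of $Z_\pm$ are its \emph{bindings}.
\end{defin}
Since $a$ and $b$ are units, $\cN(a,b)$ is a connected $\Gamma_n$-manifold with boundary. It deformation retracts onto the book. Each binding is a copy of $Z$, along which $q$ sheets meet at equal angles.

\begin{prop}\label{Pbook}
Take $\ell$ large enough in terms of $q$, and $T$ thin enough. Consider finitely many manifolds $\cN_i$ of the form $\cN(a,b)$, possibly built from different data $(q,Z,u)$, with repetitions allowed. There is a closed connected $\Gamma_n$-manifold $M$ with $\eta(M)=0$ that contains disjoint copies of the $\Gamma_n$-manifolds $\cN_i$, and such that
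\begin{equation}\label{eq:injM}
\textstyle\bigoplus_iH_e(\cN_i)\longrightarrow H_e(M)\quad\text{is injective}.
\end{equation}
\end{prop}
The proof is given in subsection \ref{sub:pbook}. From now on, $\ell$ and $T$ are chosen as in this proposition.

\subsection{Mutations}\label{sub:mut}
Suppose that $a,b,a+s,b+s$ are units. By \eqref{eq:shift}, the covers $\cN(a,b)$ and $\cN(a+s,b+s)$ are identified over $T\setminus P$, and in particular near their boundaries.

\begin{defin}
If a closed connected $\Gamma_n$-manifold contains $\cN(a,b)$, its \emph{mutant} with parameter $s$ is obtained by replacing $\cN(a,b)$ with $\cN(a+s,b+s)$.
\end{defin}
The mutant is again a closed connected $\Gamma_n$-manifold, and it has the same volume. The pullback of $\theta$ to $\cN(a+s,b+s)$ extends by zero to a class on the mutant, which we still call $\theta$. We allow $s=0$, in which case the manifold is unchanged and only the class $\theta$ is new.

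\section{The eta invariant of a mutant}\label{sec:mut}
We now compute the effect of a mutation. One formula covers both the change of the manifold and the twist by $\theta$. For $l\in G$, set
\begin{multline}\label{eq:Phi}
\Phi(a,b;s,l)=\sum_{j\in G}\eta(Z;ju)\Bigl[\sigma\bigl(j(a+s)+l\bigr)-\sigma\bigl(j(b+s)+l\bigr)\\
-\sigma(ja)+\sigma(jb)\Bigr].
\end{multline}

\begin{thm}\label{Tmut}
Let $M$ and the $\cN_i=\cN(a_i,b_i)$ be as in Proposition \ref{Pbook}. Let $M'$ be obtained by mutating each $\cN_i$ with a parameter $s_i$. Let $E$ be the flat line bundle on $M'$ with holonomy $\prod_i\mathbf e(l_i\theta_i)$. Then
\begin{equation}\label{eq:mut}
\eta(M';E)=\varepsilon\sum_i\Phi(a_i,b_i;s_i,l_i),
\end{equation}
where $\varepsilon=\pm1$ depends only on $n$ and on orientation conventions.
\end{thm}
\begin{proof}
We compute $\eta(M';E)-\eta(M)$ in three steps.

\emph{Step 1: reduction to a double.} Deform the orbifold metric of $T$, keeping it fixed near $\partial T$. We arrange that a slightly smaller copy of $T$ has a two-sided product collar along its boundary, and carries a product metric on each piece of \eqref{eq:T}. On the factors $Z$, we keep the hyperbolic metric. Pull this deformation back to $M$ and to $M'$. Both $\cN(a,b)$ and $\cN(a+s,b+s)$ are covers of degree $q$ of $T$. By the local variation formula, $\eta(M';E)-\eta(M)$ does not change. From now on, $T$ and its covers refer to the smaller copy.

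Apply Proposition \ref{Pglu}, where $A_1$ is the closure of $M\setminus\bigcup\cN_i$, $-A_2=\bigsqcup\cN(a_i,b_i)$ and $-A_3=\bigsqcup\cN(a_i+s_i,b_i+s_i)$. The bundle is trivial on $A_1$ and on $A_2$, and is $E$ on $A_3$. The hypothesis is \eqref{eq:injM}. We get
\[
\eta(M';E)-\eta(M)=\sum_i\eta(S_i;E),
\]
where, dropping the index $i$,
\[
S=\cN(a+s,b+s)\cup\bigl(-\cN(a,b)\bigr).
\]

\emph{Step 2: removal of $P$.} The manifold $S$ is a $G$-cover of the double $DT$ of $T$. By \eqref{eq:T},
\[
DT=(Z\times\Delta_+)\cup(P\times S^1)\cup(Z\times\Delta_-),
\]
where $\Delta_\pm$ is a disc with two cone points. Let $\varphi$ be the class defining this cover, and extend $\theta$ by zero to the second half of $DT$. Let $\tau$ be the suitably oriented generator of $H^1(S^1;G)$. On $P\times S^1$, we have $\varphi=u+s\tau$ and $\theta=\tau$.

Let $A_1$ be the part of $S$ over $P\times S^1$, and let $-A_3$ be the rest of $S$. Let $-A_2$ be the cover of $Z\times[0,1]\times S^1$ defined by $u+s\tau$, with the bundle $\mathbf e(l\tau)$. Then $Y_{12}$ is the cover of $W\times S^1$ defined by $u+s\tau$. The direct image of $E$ on $W\times S^1$ is
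\[
\bigoplus_{j\in G}\mathbf e(ju)\boxtimes\mathbf e\bigl((js+l)\tau\bigr).
\]
By \eqref{eq:inj} and the K\"unneth formula, the hypothesis of Proposition \ref{Pglu} holds. Since $W$ admits a hyperbolic metric, all the signatures $\sign(W;\mathbf e(ju))$ vanish. By \eqref{eq:prod}, $\eta(Y_{12};E)=0$. Therefore $\eta(S;E)=\eta(Y_{23};E)$.

\emph{Step 3: a product.} The manifold $Y_{23}$ is a $G$-cover of the Riemannian product $Z\times\Sigma$, where
\[
\Sigma=\Delta_+\cup([0,1]\times S^1)\cup\Delta_-
\]
is a sphere with four cone points. The direct image of $E$ is $\bigoplus_j\mathbf e(ju)\boxtimes E_j$, where $E_j$ is the line bundle on $\Sigma$ defined by $j\varphi+l\theta$.

The meridians $\mu_+$ and $\mu_-$ cross $P$ in the same direction, at its two opposite ends. So they turn in opposite senses around their cone points. Both senses are reversed in the second half of the double. Up to a common sign, the holonomies of $E_j$ are therefore given by
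\[
j(a+s)+l,\qquad -j(b+s)-l,\qquad -ja,\qquad jb .
\]
By \eqref{eq:prod} and \eqref{eq:sph}, we get $\eta(Y_{23};E)=\varepsilon\,\Phi(a,b;s,l)$. Since $\eta(M)=0$, this proves \eqref{eq:mut}.
\end{proof}

\section{Cotangent sums}\label{sec:cot}
In subsection \ref{sub:ind}, we iterate Theorem \ref{Tmut} with $s=0$, and obtain bindings whose twisted eta invariants are known. In subsection \ref{sub:den}, we show that mutations along these bindings produce large denominators.

Fix an integer $N\ge2$, and set $\lambda=1+N$. In this section, $q$ is a power of $N$ that divides $m$. Every integer congruent to $1$ modulo $N$ is then a unit of $G$.

\subsection{Induction on the dimension}\label{sub:ind}
Define
\[
\rho_1(x)=\cot x,\qquad\rho_{e+1}(x)=\cot x\,\bigl(\rho_e(x)-\rho_e(\lambda x)\bigr).
\]
Then $\rho_e$ is a homogeneous polynomial of degree $e$, with integer coefficients, in the functions $\cot(\lambda^ix)$. It has the parity of $e$. As $x\to0$,
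\begin{equation}\label{eq:lead}
\rho_e(x)\sim\kappa_ex^{-e},\qquad\kappa_e=\prod_{i=1}^{e-1}(1-\lambda^{-i})\neq0 .
\end{equation}

\begin{prop}\label{Pind}
For every $e\ge1$, there are a closed connected $\Gamma_{2e-1}$-manifold $Z_e$ and a class $u_e\in H^1(Z_e;G)$ such that the function $f_e(j)=\eta(Z_e;ju_e)$ satisfies
\begin{equation}\label{eq:fe}
\widehat f_e(g)=\pm\, i^e\rho_e(\pi g/q)\quad\text{for }g\neq0,
\end{equation}
with a sign that does not depend on $g$.
\end{prop}
\begin{proof}
For $e=1$, take the quotient of $\HH^1$ by an infinite cyclic subgroup of $\Gamma_1$, and use \eqref{eq:four} and \eqref{eq:circ}.

Given $(Z_e,u_e)$, form $\cN(1,\lambda)$. Let $Z_{e+1}$ be a manifold containing it, as in Proposition \ref{Pbook}, and set $u_{e+1}=\theta$. By Theorem \ref{Tmut}, $f_{e+1}(l)=\varepsilon\,\Phi(1,\lambda;0,l)$. The last two terms in \eqref{eq:Phi} do not depend on $l$. So for $g\ne0$,
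\[
\widehat f_{e+1}(g)=\varepsilon\,\widehat\sigma(g)\bigl(\widehat f_e(-g)-\widehat f_e(-\lambda g)\bigr).
\]
By \eqref{eq:four} and the parity of $\rho_e$, this is \eqref{eq:fe} for $e+1$.
\end{proof}

\subsection{Denominators}\label{sub:den}
Fix $k\ge1$. Take $(Z,u)=(Z_{2k-1},u_{2k-1})$, so that $n=4k-1$, and write $\rho=\rho_{2k-1}$. For a positive integer $a\equiv1\bmod N$, set
\begin{align*}
D_q(a)&=\frac1q\sum_{h=1}^{q-1}\cot(\pi h/q)\,\rho(a\pi h/q),\\
\delta_q(a)&=D_q(a)-2D_q(a+N)+D_q(a+2N).
\end{align*}
Each term of $D_q(a)$ is a combination of products of $2k$ cotangents. So the sum lies in the $q$-th cyclotomic field and is Galois invariant, and $D_q(a)\in\Q$.

By Fourier inversion and \eqref{eq:fe}, with a sign that does not depend on $a$,
\[
\sum_jf_{2k-1}(j)\sigma(ja)=\frac1q\sum_{h\ne0}\widehat\sigma(h)\widehat f_{2k-1}(-ah)=\pm D_q(a).
\]
Therefore
\begin{equation}\label{eq:delta}
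\Phi(a,a+N;N,0)=-\Phi(a+N,a+2N;-N,0)=\pm\,\delta_q(a).
\end{equation}
Note that $\delta_q(a)$ depends only on $k,N,q,a$, and not on $m$ or $F$.

\begin{prop}\label{Pden}
There is $a\equiv1\bmod N$ such that, for every prime $p$ dividing $N$, the $p$-adic valuation of $\delta_q(a)$ tends to $-\infty$ as $q$ tends to infinity through the powers of $N$.
\end{prop}
\begin{proof}
We follow the proof of the reciprocity law in \cite{Za}. Fix $a$, and set $\psi(x)=\cot x\,\rho(ax)$. Let $C(a)\in\Q$ be the constant term of the Laurent series of $\psi$ at $0$.

The function $\cot(qx)\psi(x)$ has period $\pi$, and its limits as $\mathrm{Im}\,x\to\pm\infty$ do not depend on $q$. So the sum of its residues modulo $\pi$ does not depend on $q$. These residues are of three kinds.
\begin{itemize}
\item The residues at $\pi h/q$, $0<h<q$, add up to $D_q(a)$.
\item The residue at $0$ is the sum of $C(a)/q$ and of a fixed polynomial in $q$.
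\item Any other pole $x_0$ is a fixed rational multiple of $\pi$ whose denominator is prime to $N$. The residue there is a fixed polynomial in $q$ and $\cot(qx_0)$, and $\cot(qx_0)$ takes finitely many values.
\end{itemize}
Hence $D_q(a)+C(a)/q$ stays in a finitely generated subgroup of $\C$. As it is rational, its denominator is bounded independently of $q$. It is then enough to find $a$ such that
\begin{equation}\label{eq:C}
C(a)-2C(a+N)+C(a+2N)\neq0 .
\end{equation}

Write $\cot x=\sum_{j\ge0}\beta_jx^{2j-1}$, where no $\beta_j$ vanishes, and $\rho(x)=\sum_ir_ix^i$. Then
\[
C(a)=\sum_{j=0}^k\beta_j\,r_{1-2j}\,a^{1-2j}.
\]
By \eqref{eq:lead}, $r_{1-2k}\ne0$. So the left-hand side of \eqref{eq:C} is a rational function of $a$ with a pole at $0$. It has finitely many zeros, and we can choose $a$ as required.
\end{proof}

\section{The values of the eta invariant}\label{sec:val}
We can now prove the main result. Its consequences are stated in Corollary \ref{Cmain}.

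\begin{thm}\label{Tmain}
Let $k\ge1$.
\begin{enumerate}
\item If $M$ is a closed oriented arithmetic hyperbolic manifold of simplest type and of dimension $4k-1$, then $\eta(M)\in\Q$.
\item For any $r_1,\ldots,r_\nu\in\Q$, there are such manifolds $M_1,\ldots,M_\nu$ with $\eta(M_i)=r_i$. They can be taken to be commensurable and of equal volume, and they exist in infinitely many commensurability classes.
\end{enumerate}
\end{thm}
\begin{proof}
(1) Diagonalize the quadratic form. A torsion-free principal congruence subgroup of its integral orthogonal group is normalized by a reflection. The corresponding manifold has an isometry that reverses the orientation, so its eta invariant is zero. It has a finite cover in common with $M$, and we conclude by \eqref{eq:rat}.

(2) Apply Proposition \ref{Pden} with $N=2$. We get a power $q_0$ of $2$ and an integer $a_0$ such that $\delta_0=\delta_{q_0}(a_0)$ is not zero.

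Now let $N$ be an even integer divisible by the numerator of $\delta_0$ and by the denominators of the $r_i$. Apply Proposition \ref{Pden} to this $N$. We get an integer $a_1$ and a power $q_1\geq3$ of $N$, divisible by $q_0$, such that $\delta_1=\delta_{q_1}(a_1)$ satisfies $v_p(\delta_1)\le v_p(r_i)$ for all $i$ and all $p$ dividing $N$. If $p$ does not divide $N$, then $v_p(\delta_0)\le0\le v_p(r_i)$. Therefore
\[
r_i\in\Z\delta_0+\Z\delta_1\quad\text{for all }i.
\]

Build the groups $\Gamma_n$ with $m=q_1$. The constructions of section \ref{sec:cot} can be made in this one tower, both for $q_0$ and for $q_1$. By \eqref{eq:delta}, we obtain four manifolds of the form $\cN(a,b)$, of dimension $4k-1$, whose mutations contribute $\delta_0,-\delta_0,\delta_1,-\delta_1$ to \eqref{eq:mut} when $l=0$.

By Proposition \ref{Pbook}, there is a manifold $M$ containing as many copies of these four manifolds as we wish. Mutate a suitable set of copies, and take $s=0$ for the others. By Theorem \ref{Tmut}, we can obtain in this way a mutant $M_i$ with $\eta(M_i)=r_i$. All the $M_i$ are closed connected $\Gamma_{4k-1}$-manifolds, with the volume of $M$.

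Finally, $F$ is an invariant of the commensurability class. It can be any totally real field other than $\Q$ that contains $\cos(2\pi/m)$.
\end{proof}

\begin{cor}\label{Cmain}
In every dimension $4k-1$, the following hold.
\begin{enumerate}
\item The eta invariants of closed oriented hyperbolic manifolds are dense in $\R$.
\item Every root of unity is of the form $\mathcal Z_M(0)$.
\item Infinitely many commensurability classes contain closed oriented hyperbolic manifolds that do not bound geometrically.
\end{enumerate}
\end{cor}
\begin{proof}
The first two statements follow from Theorem \ref{Tmain} and \eqref{eq:millson}. For the third, we repeat the argument of \cite{LR}. Suppose that $M$ is the totally geodesic boundary of a compact oriented hyperbolic manifold $V$. The boundary correction to \eqref{eq:aps} vanishes with the second fundamental form, so $\eta(M)=-\sign(V)\in\Z$. It remains to take $r\notin\Z$ in Theorem \ref{Tmain}.
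\end{proof}

\section{Galois conjugates and geometric boundaries}\label{sec:gal}
Here we give an obstruction to bounding that survives in all finite covers. This section is independent of sections \ref{sec:book}--\ref{sec:val}.

\subsection{An odd characteristic number}
Let $Y$ be a closed oriented manifold of odd dimension $n$. Let $(E,\nabla)$ be a complex flat bundle on $Y$, not necessarily unitary. Choose a Hermitian metric $h$ on $E$, and set
\[
\omega=h^{-1}\nabla h,\qquad v(Y,E)=\int_Y\mathrm{Tr}\left[\omega^n\right].
\]
On a manifold of any dimension, the form $\mathrm{Tr}[\omega^n]$ is closed, and its class does not depend on $h$ \cite{BL}. So $v(Y,E)=0$ when the pair $(Y,E)$ is a boundary. The number $v$ is additive in $E$, and it is multiplied by the degree in a finite cover. If $U$ is a unitary flat bundle, then $v(Y,U)=0$ and $v(Y,E\otimes U)=\mathrm{rk}(U)\,v(Y,E)$.

Let $\mathsf V,\mathsf S^+,\mathsf S^-$ be the complex vector and half-spin representations of $\Spin(n,1)$. They define flat bundles on any hyperbolic manifold $Y$ whose holonomy is lifted to $\Spin(n,1)$. For the canonical metric on $\mathsf S^+$, $\omega(X)$ is a nonzero constant multiple of Clifford multiplication by $X$. The product of an orthonormal basis acts as a nonzero scalar, since $n$ is odd. So $\mathrm{Tr}[\omega^n]$ is a nonzero constant multiple of the volume form, and
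\begin{equation}\label{eq:spin}
v(Y,\mathsf S^+)\neq0.
\end{equation}

For $\gamma\in\mathrm{Aut}(\C)$, let $E^\gamma$ be the flat bundle obtained by applying $\gamma$ to the holonomy matrices of $E$.

\begin{prop}\label{Pgal}
If a closed oriented hyperbolic manifold $Y$ of odd dimension bounds geometrically, then $v(Y,\mathsf V^\gamma)=0$ for all $\gamma\in\mathrm{Aut}(\C)$.
\end{prop}
\begin{proof}
The holonomy of the hyperbolic manifold bounded by $Y$ gives a flat extension of $\mathsf V\oplus\C$. Its conjugate by $\gamma$ is a flat extension of $\mathsf V^\gamma\oplus\C$.
\end{proof}

\subsection{Dimensions $3$ and $7$}
An arithmetic hyperbolic $3$-manifold is defined by a field $\mathsf k\subset\C$ with exactly one complex place, and by a quaternion algebra over $\mathsf k$ that is ramified at all real places \cite{MaR}. If $\mathsf k$ has odd degree, then $\mathsf k\neq\overline{\mathsf k}$. This is the case for the Weeks manifold, whose field is cubic.

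An arithmetic hyperbolic $7$-manifold is \emph{trialitarian} if it is defined by a group of type ${}^3D_4$ or ${}^6D_4$ over a totally real field $F$. Closed manifolds of this kind exist \cite{BC}.

\begin{thm}\label{Tvirt}
Let $M$ be a closed oriented arithmetic hyperbolic manifold. Suppose either that $\dim M=3$ and $\mathsf k\ne\overline{\mathsf k}$, or that $\dim M=7$ and $M$ is trialitarian. Then no closed oriented manifold commensurable with $M$ bounds geometrically.
\end{thm}
\begin{proof}
Any such manifold has a finite cover $Y$ whose holonomy lifts to the rational points of the simply connected algebraic group. Since $v$ is multiplicative in covers, by Proposition \ref{Pgal} it is enough to find $\gamma$ with $v(Y,\mathsf V^\gamma)\neq0$.

In dimension $3$, we have $\mathsf V=\mathsf S^+\otimes\mathsf S^-$. Here $\mathsf S^+$ and $\mathsf S^-$ are the splittings of the quaternion algebra at the two complex embeddings of $\mathsf k$. Since $\overline{\mathsf k}\not\subset\mathsf k$, some $\gamma\in\mathrm{Aut}(\C/\mathsf k)$ moves the conjugate embedding. Its image is not the identity embedding, which is fixed by $\gamma$. So it is real. The algebra is ramified there, hence $(\mathsf S^-)^\gamma$ is unitary. Also $(\mathsf S^+)^\gamma\simeq\mathsf S^+$. Therefore $v(Y,\mathsf V^\gamma)=2v(Y,\mathsf S^+)$, which is not zero by \eqref{eq:spin}.

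In dimension $7$, the group $\mathrm{Aut}(\C/F)$ permutes the three outer vertices of the Dynkin diagram transitively. These vertices correspond to $\mathsf V,\mathsf S^+,\mathsf S^-$. So there is $\gamma$ with $\mathsf V^\gamma\simeq\mathsf S^+$, and we use \eqref{eq:spin} again.
\end{proof}

\begin{remk}
For the manifolds in Theorem \ref{Tvirt}, one expects $\eta(M)$ to be irrational; see \cite{NY} for dimension $3$. We do not prove this. Nor do we treat the groups of higher rank in the list of Moscovici and Stanton, whose quotients do not contain the hypersurfaces used here.
\end{remk}

\section{Proofs of the embedding results}\label{sec:emb}
It remains to prove Theorem \ref{Temb} and Proposition \ref{Pbook}. The holonomy of a book is not contained in any prescribed congruence subgroup. This is why the argument below must deal with the torsion of $\Gamma$.

\subsection{Proof of Theorem \ref{Temb}}\label{sub:pemb}
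By \cite{BHW,HW2}, the hyperbolic group $\Gamma$ has a subgroup $\Gamma_*$ of finite index that is the fundamental group of a compact special cube complex. We use three known consequences.
\begin{enumerate}
\item[(a)] Every convex cocompact subgroup of $\Gamma$ is an intersection of subgroups of finite index \cite{BHW,HW1}.
\item[(b)] Every convex cocompact subgroup of $\Gamma_*$ is a retract of a subgroup of finite index of $\Gamma_*$ \cite{BHW,HW1}.
\item[(c)] Every convex cocompact subgroup of $\Gamma$ is hyperbolic and virtually compact special \cite{HW1}. It is therefore good in the sense of Serre: it has the same cohomology as its profinite completion, for all finite coefficient modules \cite{MZ}.
\end{enumerate}
Each property required of $\Gamma'$ passes to smaller subgroups of finite index that contain $\Lambda$. So we can establish these properties one at a time.

\emph{Absence of torsion.} We argue as in \cite{MZ}. By (a), applied to the subgroups of finite index of $\Lambda$, the closure of $\Lambda$ in $\widehat\Gamma$ is the profinite completion $\widehat\Lambda$. Since $\Lambda$ has finite cohomological dimension, so does $\widehat\Lambda$, by (c). Thus $\widehat\Lambda$ is torsion-free.

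The nontrivial torsion elements of $\Gamma$ form finitely many conjugacy classes, and they stay nontrivial in $\widehat\Gamma$. Their conjugates in $\widehat\Gamma$ form a compact set that does not meet $\widehat\Lambda$. So some open subgroup containing $\widehat\Lambda$ avoids this set. Its intersection with $\Gamma$ is torsion-free.

\emph{Embedding of $K$.} Choose a compact set of $\HH^n$ that projects onto $K$. Only finitely many elements of $\Gamma\setminus\Lambda$ move it to meet itself. By (a), a subgroup of finite index containing $\Lambda$ avoids them all.

\emph{Homology.} By (a), applied to $\ker u$, there is a normal subgroup $\Gamma^0$ of finite index in $\Gamma$, contained in $\Gamma_*$, such that $\Lambda^0=\Lambda\cap\Gamma^0$ lies in $\ker u$. By (b), $\Lambda^0$ is a retract of a subgroup of finite index of $\Gamma^0$. Let $\Gamma^1$ be the intersection of the conjugates of this subgroup by elements of $\Lambda$. Then $\Gamma^1$ has finite index, it is normalized by $\Lambda$, it retracts onto $\Lambda^0$, and $\Gamma^1\cap\Lambda=\Lambda^0$.

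Set $\Gamma'=\Gamma^1\Lambda$. Then $\Gamma'/\Gamma^1=\Lambda/\Lambda^0$, so $u$ extends to $\Gamma'$. The map $H_*(\Lambda^0)\to H_*(\Gamma^1)$ is injective, and it commutes with the finite group $\Lambda/\Lambda^0$. Taking isotypic components gives statement (2). \qed

\subsection{Proof of Proposition \ref{Pbook}}\label{sub:pbook}
We first treat one book, then several, and finally we arrange that $\eta(M)=0$.

\emph{One book.} The universal cover $\mathcal B$ of a book is a union of convex subsets of $\HH^{n-1}$, glued in a tree-like way along copies of $\HH^{n-2}$. So it is a $\mathrm{CAT}(-1)$ space. Distinct lifts of the bindings are at distance at least $\ell$ from each other.

The developing map sends a geodesic of $\mathcal B$ to a broken geodesic of $\HH^n$. All its segments have length at least $\ell$, except perhaps the first and the last, which we may extend. At a break, the two unit vectors pointing away from the break have the form $(-t,w\nu)$ and $(t,w\nu')$. Here $t$ is tangent to the binding, $|t|^2+w^2=1$, and $\nu,\nu'$ are the unit normals to the binding in two distinct sheets. Their scalar product is at most $\max(0,\cos(2\pi/q))$. So the angle at each break is at least $\min(\pi/2,2\pi/q)$.

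If $\ell$ is large in terms of $q$, such broken geodesics are uniform quasigeodesics with distinct endpoints. Hence the developing map is an injective quasi-isometric embedding of $\mathcal B$. It follows that the holonomy is an isomorphism onto a torsion-free convex cocompact subgroup $\Lambda\subset\Gamma_n$. This subgroup has infinite index, since the book has dimension $n-1$. The book embeds in $\Lambda\backslash\HH^n$, and this embedding is a homotopy equivalence. If $T$ is thin enough, the same holds for $\cN(a,b)$.

\emph{Several books.} We add to the family $(\cN_i)$ a closed hypersurface $W_0$, the quotient of $\HH^{n-1}$ by a torsion-free subgroup of finite index of $\Gamma_{n-1}$. We then have finitely many torsion-free convex cocompact subgroups $\Lambda_i\subset\Gamma_n$ of infinite index, with compact subsets $K_i\subset\Lambda_i\backslash\HH^n$.

We use Klein's combination theorem. Each $\Lambda_i$ has a nonempty domain of discontinuity. So there is a half-space $\Pi_i$ whose $\Lambda_i$-translates have disjoint closures at infinity and miss the inverse image of $K_i$. Since $\Gamma_n$ is cocompact, some $g\in\Gamma_n$ maps the closure of the complement of $\Pi_2$ into the interior of $\Pi_1$. Then $\Lambda_1$ and $g\Lambda_2g^{-1}$ generate their free product. This group is convex cocompact of infinite index, and its quotient contains disjoint copies of $K_1$ and $K_2$.

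Iterating, we obtain a free product $\Lambda$ of conjugates of all the $\Lambda_i$. In positive degrees, its homology is the direct sum of the $H_*(\Lambda_i)$. By Theorem \ref{Temb}, there is a closed connected $\Gamma_n$-manifold $M_0$ containing disjoint copies of the $\cN_i$ and of $W_0$, whose homologies inject jointly in positive degrees.

\emph{Vanishing of $\eta$.} In particular, the class of $W_0$ is not zero in $H_{n-1}(M_0)$, so $W_0$ does not separate $M_0$. Let $A$ be the connected manifold obtained by cutting $M_0$ along $W_0$, and let $M$ be the double of $A$. The reflection in $\HH^{n-1}$ preserves $\mathcal L_n$, so $M$ is a closed connected $\Gamma_n$-manifold. The exchange of its two halves reverses the orientation, hence $\eta(M)=0$.

Place the $\cN_i$ in the first half. The sum of the $H_e(\cN_i)$ injects in $H_e(A)$, because it injects in $H_e(M_0)$. Since $A$ is a retract of $M$, we get \eqref{eq:injM}. \qed

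\end{document}
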